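\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\La}{\Lambda}

\title[The velocity exponent at depinning]{The velocity exponent at the depinning transition for an interface with long-range elasticity}
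\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An elastic interface pulled through a random medium starts to move at a critical force $f_c$, and its velocity is expected to behave like $(f-f_c)^\beta$. For discontinuous pinning forces mean-field theory gives $\beta=1$, and this value is predicted to be exact when the elastic interaction decays slowly enough. We study this question for an interface over $\Z^d$, $d\ge1$, with elastic kernel $J(z)\asymp|z|^{-d-\alpha}$ and Poisson distributed pinning points. We show that for every sufficiently small fixed $\alpha>0$ the velocity is equal to $f-f_c$ up to logarithmic factors. In particular the velocity exponent exists and takes its mean-field value.\\
{\it Keywords: Depinning transition, Quenched disorder, Mean-field exponents, Avalanches.}
\end{abstract}

\maketitle

\section{Introduction}

Magnetic domain walls, contact lines and crack fronts are all modeled by an elastic interface driven through quenched disorder. A small force is balanced by the impurities, while a large one produces a steady motion. Fisher \cite{F85} proposed to view the passage from one regime to the other as a critical phenomenon, with the velocity as order parameter. The resulting theory has been much developed in the physics literature, see \cite{NF,LNST,F98}.

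\medskip

Mathematical work has mostly concerned the existence of the two regimes. Pinning at small force is proved in \cite{DDS}, and in \cite{DST} for nonlocal elasticity. For unbounded obstacles, pinning at large force is excluded in \cite{CDL}, and positive velocity at large force is proved in \cite{DS}. Bodineau and Teixeira \cite{BT} gave a finite size criterion for positive velocity, and used it to rule out an intermediate regime for a class of Lipschitz interfaces. A recent ballisticity criterion for geometric motions is found in \cite{FI}.

\medskip

These results do not say how the velocity vanishes at the threshold. The purpose of this paper is to answer that question for a translation invariant model in finite dimension, with summable elastic interactions.

\subsection{The driven interface model}

Let $(P_x)_{x\in\Z^d}$ be independent Poisson processes of rate one on $\R$. For $a\in\R^{\Z^d}$ we let $\fl a$ be the field
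$$\fl a_x:=\max\big(P_x\cap(-\infty,a_x]\big).$$
Given $\alpha\in(0,1)$, the elastic kernel is
$$J(z):=c_\alpha(1+\|z\|_2^2)^{-(d+\alpha)/2},\qquad \sum_{z\in\Z^d}J(z)=1.$$
Fix a driving force $f\ge0$. The interface starts from $u(0)\equiv0$, and the force acting on the site $x$ at time $t\in\mathbb N$ is
$$F_x(t):=f+\sum_zJ(z)\big(u_{x+z}(t)-u_x(t)\big).$$
At each step every site advances to the farthest pinning point that its force allows it to reach:
\begin{equation}\label{dyn}
u(t+1):=\max\big(u(t),\fl{u(t)+F(t)}\big).
\end{equation}
This is a quenched Edwards--Wilkinson automaton in the spirit of Leschhorn \cite{Le}. The wells have Poisson positions, and the strength of a well is the length of the gap which follows it. One has $0\le u(t)\le ft$, and $u(t)$ is nondecreasing in $t$ and in $f$. We define
$$\underline v(f):=\liminf_{t\to\infty}\frac{\E[u_0(t)]}t,\qquad \overline v(f):=\limsup_{t\to\infty}\frac{\E[u_0(t)]}t .$$

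\subsection{The mean-field prediction for the velocity}

If $\sum_zJ(z)u_{x+z}$ is replaced by its expectation, then $u+F$ is deterministic, and the velocity is easily seen to be $(f-1)_+$. For the true model one expects
$$v(f)\approx(f-f_c)^\beta \quad\text{as } f\downarrow f_c,$$
with an exponent which depends on $d$ and $\alpha$. The upper critical dimension is predicted to be $2\alpha$. Below it the renormalization group gives $\beta<1$ \cite{NF,EK}. Above it one should have $\beta=1$ when the pinning force is discontinuous, as it is here \cite{F98,LNST}. We refer to \cite{KJ} for a numerical study of these regimes.

\medskip

The prediction $\beta=1$ rests on computations for infinite-range interactions. Even in that setting it requires care, as the exactly solved example of Vannimenus and Derrida \cite{VD} shows. We know of no published proof of it for an elastic interface in finite dimension.

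\section{Presentation of the results}

\subsection{Results}

Our result confirms the prediction in every dimension when $\alpha$ is small.

\begin{theorem}\label{main}
For every $d\ge1$ there exists $\alpha_0>0$ such that for each $\alpha\in(0,\alpha_0]$ the following holds for some positive constants $f_c$, $C$ and $\delta_0$.
\begin{itemize}
\item[(i)] For $f\le f_c$ one has $\overline v(f)=0$.
\item[(ii)] For $\delta\in(0,\delta_0)$ one has
$$\delta\,|\log\delta|^{-C}\le\underline v(f_c+\delta)\le\overline v(f_c+\delta)\le\delta\,|\log\delta|^{C}.$$
\end{itemize}
In particular the transition is continuous, the velocity is positive for all $f>f_c$, and $\beta=1$.
\end{theorem}

\begin{remark}
The kernel is fixed while $\delta$ tends to zero. The error made by the mean-field approximation does not tend to zero with $\delta$, so the theorem cannot be obtained by comparison with the infinite-range model.
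\end{remark}

\begin{remark}
We do not reach the full conjectured range $\alpha<d/2$, and we do not remove the logarithms. The smallness of $\alpha$ is used in Proposition \ref{conc} and in the induction of Section \ref{secind}. The Poisson structure is used to describe avalanches by fresh randomness.
\end{remark}

\subsection{The branching picture and its difficulties}

A jump pushes the other sites, and some of them jump in turn. The explanation for $\beta=1$ is that these avalanches are close to critical branching processes \cite{F98,LW}. The difficulty is that they run in an environment built by the earlier ones, whose law is not explicit. A small error on the mean offspring is amplified without bound at the threshold.

\medskip

We cut the kernel at a range $\ell$ and regard the longer bonds as an external drive. By statistical tilt symmetry, one unit of input then sends on average exactly one unit of push into the longer bonds. We show that this remains true conditionally on the current state, up to a power of $\ell$. We then freeze the moving interface at a given time and let it relax at larger and larger ranges. The amount of undelivered push is almost the same at all ranges. At the smallest range it is comparable to the velocity, and at the largest one it is $f-f_c$.

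\medskip

Several tools are borrowed. The order independence of relaxations goes back to Middleton \cite{Mi} and Dhar \cite{Dh}, and the tilt symmetry to \cite{SVBO}. The induction tolerates a few bad boxes, as in the multiscale analysis of \cite{FS}. To treat states which depend on the disorder, we combine concentration with a union bound over a skeleton of small entropy. This device is used in \cite{FFS} for the random field Ising model and by Lacoin \cite{La} for sparse configurations of the pinning model. Related counts of interface profiles appear in \cite{CDL,DS}.

\section{Preliminaries}

\subsection{Notation}

We write $|z|$ for the sup norm, $\av_A$ for the average over a set $A$, and $\nabla$ for a discrete derivative in a coordinate direction. Kernels act by convolution. Lengths are rounded to integers without mention. We fix
$$\kappa:=10^{-3}/d,\qquad \theta:=\kappa/(100d),\qquad\text{and assume }\alpha\le\theta^7 .$$
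Except in Sections \ref{secreg}--\ref{secend}, constants depend only on $d$. From Section \ref{secenv} on, all scales are larger than such a constant.

Set $\|X\|_\psi:=\inf\{s: \E e^{|X|/s}\le2\}$. We use two standard inequalities. For independent centered variables, $\|X_1+\dots+X_n\|_\psi\le C\sqrt n\max_i\|X_i\|_\psi$ (Bernstein, see \cite{Ve}). If a function $\Phi$ of independent variables changes by at most $c_i$ when the $i$-th one is modified, then $\PP(|\Phi-\E\Phi|>t)\le2\exp(-2t^2/\sum c_i^2)$ (McDiarmid \cite{McD}).

\medskip

Let $\chi$ be smooth, radial and nonincreasing, with $\chi=1$ for $\|z\|_2\le1/2$ and $\chi=0$ for $\|z\|_2\ge1$. For $\ell\ge1$ set
$$J_\ell(z):=J(z)\chi(z/\ell),\qquad J^\ell:=J-J_\ell,\qquad\mu_\ell:=\|J^\ell\|_1 .$$
Since $c_\alpha$ is of order $\alpha$, we have
\begin{equation}\label{ker}
c\ell^{-\alpha}\le\sum_{|z|\ge\ell}J(z)\le\mu_\ell\le C\ell^{-\alpha},\qquad|\nabla J^\ell(z)|\le C(\ell+|z|)^{-d-1-\alpha}.
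\end{equation}
For $r<\ell$ the kernel $Q=J_\ell-J_r$ has mass $\mu_r-\mu_\ell$. If $\overline Q(z)$ and $\underline Q(z)$ are its maximum and minimum within distance $r^{1-\theta}$ of $z$, then
\begin{equation}\label{smooth}
\|\overline Q-\underline Q\|_1\le Cr^{-\theta}.
\end{equation}
Finally, let $q\ge0$ satisfy $\|q\|_1\le1-\eta$ and $q(z)\le A|z|^{-d}$. A path of $k$ steps from $0$ to $z$ has a step of length at least $|z|/k$, and hence
\begin{equation}\label{green}
\sum_{k\ge1}q^{*k}(z)\le CA\,\eta^{-d-2}|z|^{-d}.
\end{equation}

\subsection{Finite systems and avalanches}

An \emph{input} field $a$ determines the heights $\fl a$ and the \emph{stress} $y=a-\fl a$. When $a_x$ rises past a point $p\in P_x$, the site jumps to $p$ from the previous point $p^-$. We say that $p$ is \emph{crossed}, and that its \emph{cost} is $1+p-p^-$.

To \emph{relax} a finite set $\La$ at range $\ell$ means the following. For each jump of length $\xi$ at a site $z\in\La$, we add the push $\xi J_\ell(\cdot-z)$ to the inputs in $\La$, until no push is left. By monotonicity the result does not depend on the order in which the pushes are delivered.

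A \emph{system} is a pair $(\La,\ell)$. We let $M$ be the restriction of $J_\ell$ to $\La\times\La$ and set $G:=(I-M)^{-1}$. Given a \emph{drive} $g\in\R^\La$, call $V$ a supersolution if $\fl{MV+g}\le V$. The gaps of $P_x$ near $-n$ are $o(n)$. Hence for $n$ large the constant $-n$ lies below its own image and below every supersolution. Iterating from it gives, in finitely many steps, the least supersolution $U[g]$. It is nondecreasing in $g$ and satisfies
$$U[g]=\fl{a[g]},\qquad a[g]:=MU[g]+g .$$
We write $y[g]$ for its stress. Shifting each $P_x$ by $(Gg)_x$ gives the tilt symmetry:
\begin{equation}\label{sts}
\text{the law of }\big(U[g]-Gg,\ y[g]\big)\text{ does not depend on }g.
\end{equation}
We have $U[0]\le0$. If $\min U[0]=-n$ is attained at $x$, then $P_x$ has no point in $(-n,-(1-\mu_\ell)n]$. So $U[0]$ has exponential tails, with uniform constants when $\La$ is a single site.

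\medskip

We call a state \emph{explored} if it is reached by raising inputs, each decision being based only on the points below the current inputs. This is the case for the states of \eqref{dyn}, with input $u(t)+F(t)$. It is also the case for $a[g]$, by letting $n\to\infty$ above. Given an explored state, the points above the inputs are independent Poisson processes.

Suppose that input is delivered continuously to an explored state. A point is then hit at $x$ at rate one per unit of input received by $x$. We call this a \emph{trigger}, and the relaxation which follows an \emph{avalanche}. Its conditional law depends only on the stress $y$, and is as follows. Take independent Poisson processes $P'_z$ on $(0,\infty)$ and add the point $0$ to $P'_x$. The displacement $\Delta$ is the least solution of
$$\Delta_z=y_z+\max\big(P'_z\cap[0,(J_\ell\Delta)_z]\big),$$
with $\Delta_z=0$ if this set is empty, and with $z$ restricted to the set being relaxed. We write $\sP_{y,x}$ and $\sE_{y,x}$ for the law of this \emph{$\ell$-avalanche} without restriction. Its mass is $S:=\sum_z\Delta_z$, and its total cost is denoted by $\cC$. It stays within distance $\ell\,\cC$ of $x$, and a restriction can only make it smaller.

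\subsection{A concentration inequality}

\begin{proposition}\label{conc}
If $\alpha$ is small enough, then for every system, every $R\ge1$ and every $q$ supported in a cube of side $R$ with $|q|\le R^{-d}$,
$$\|\langle q,U-\E U\rangle\|_\psi\le CR^{-1/4}.$$
\end{proposition}

\begin{proof}
Fix $\ell$ and a finite set $\La_0$. Let $W_j$ be the supremum of the left-hand side over $\La\subset\La_0$ and over $0\le q\le2^{-jd}$ supported in a cube of side $2^j$. Then $W:=\sup_j2^{j/4}W_j$ is finite, and it is enough to bound it by a constant.

Fix such $\La$ and $q$, and by \eqref{sts} choose $g$ so that $\E U=0$. Let $n$ be a large integer and $k:=(j-n)_+$. Cut the cube supporting $q$ into cubes $B$ of side $2^k$, and let $d_x$ be the distance from $x\in B$ to $B^c$. For $x\in B$ set
$$c_x:=\sum_{x'\in\La\setminus B}J_\ell(x-x')U_{x'}.$$
The restriction of $U$ to $B$ is the least supersolution $U_B[g+c]$ of the system $(\La\cap B,\ell)$. Indeed a smaller one would give a smaller supersolution in $\La$.

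Using the partition of unity $\chi(z/2^i)-\chi(z/2^{i-1})$, write $c=\sum_{i\ge1}c^i$. The kernel of $c^i$ has range $2^i$, so $c^i_x=0$ unless $d_x<2^i$. Its derivatives of order $m\le d$ are bounded by $C\alpha2^{-i(d+\alpha+m)}$. On a cube of side $s$, any function satisfies
$$\max|\varphi|\le C\sum_{I\subset\{1,\dots,d\}}s^{|I|}\av|\nabla^I\varphi| .$$
Hence, for each $B$, the maximum of $|c^i|$ over a cube of side $2^i$ has norm at most $C\alpha2^{-\alpha i}W_i$. At most $2^{d(n+|j-i|)}$ such maxima are needed to cover all the cubes $B$. Thus for $t\ge1$, with probability at least $1-e^{-t}$, we have $|c|\le tb$, where
$$b_x:=C\alpha\sum_i2^{-\alpha i}(n+|j-i|)W_i\ind_{\{d_x<2^i\}}.$$

On this event $\langle q,U\rangle$ lies between the two sums $\sum_B\langle q,U_B[g\pm tb]\rangle$. By \eqref{sts} their means are $m_0\pm t\sigma$, where $m_0$ does not depend on $t$ and $\sigma=\sum_B\langle q,G_Bb\rangle$. The matrix $G_B$ is symmetric and $G_B1\le C2^{\alpha k}$, so
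$$\sigma\le C\alpha\sum_i2^{\alpha(k-i)}\min(1,2^{i-k})(n+|j-i|)W_i\le C_n\alpha2^{-j/4}W .$$
The terms of each sum are independent. Their total fluctuation has norm at most $C2^{-nd/2}W_{j-n}$ if $j\ge n$, and at most $C$ if $j<n$, since the cubes are then single sites. It follows that
$$W\le C_n+(C2^{-n/4}+C_n\alpha)W .$$
We choose first $n$ and then $\alpha$ so that the last factor is at most $1/2$.
\end{proof}

In particular $U_x$ and $a_x$ have fluctuations of bounded norm. As $a_x$ stays close to a deterministic point, we also have $\|y_x\|_\psi\le C$.

\subsection{Envelopes and the critical force}\label{secenv}

For a cube $B$ of side $D$, the index $B$ refers from now on to the system $(B,D)$. Let $d_x$ be the distance from $x$ to $B^c$, and set
$$b_x:=D^{-\kappa}(D/d_x)^{1/4},\qquad\text{so that}\quad\sum_Bb_x\le CD^{d-\kappa}.$$
For $\gamma\in\R^B$ let $a^\pm:=a_B[\gamma\pm b]$ and $U^\pm:=\fl{a^\pm}$. The \emph{envelope} of $(B,\gamma)$ is the set of input fields which lie between $a^-$ and $a^+$ on $B$. It depends only on $(P_x)_{x\in B}$. Separating the sites with $d_{x'}\ge D/32$ from the others and using \eqref{green}, we find
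\begin{equation}\label{inner}
2(G_Bb)_x\le D^{-\kappa/2}\qquad\text{if }d_x\ge D/16 .
\end{equation}

Given a system $(\La,\ell)$ with $B\subset\La$ and $\ell\ge D$, set $\gamma_B(g):=\E(a[g]-M_BU[g])$ on $B$. By \eqref{sts},
\begin{equation}\label{gam}
|\gamma_B(g)-\gamma_B(g')|\le2\max_B|G(g-g')| .
\end{equation}

\begin{lemma}\label{env}
If $|\gamma-\gamma_B(g)|\le D^{-\kappa}/2$, then $a[g]$ belongs to the envelope of $(B,\gamma)$ with probability at least $1-\exp(-D^{1/5})$.
\end{lemma}

\begin{proof}
Let $c:=a[g]-M_BU[g]$ on $B$. As in the previous proof, $a[g]=a_B[c]$ on $B$. The random part of $c_x$ involves only bonds of length at least a constant times $d_x$. Summing Proposition \ref{conc} over dyadic shells gives $\|c_x-\E c_x\|_\psi\le Cd_x^{-1/4}$. A union bound then gives $|c-\E c|\le b/2$ with the stated probability.
\end{proof}

Set $f_D:=\E\av_By_B$. We call $(B,\gamma)$ \emph{thin} if the two following conditions hold.
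\begin{itemize}
\item The sum of $\sum_B(a^+-a^-)$, $\sum_B(U^+-U^-)$ and the number of points crossed between $a^-$ and $a^+$ is at most $D^{d-0.9\kappa}$.
\item The average over $B$ of the stress of $a^-$ is within $D^{-\kappa}$ of $f_D$.
\end{itemize}
The two sums have mean $2\langle G_B1,b\rangle\le CD^{d-\kappa+\alpha}$. They are concentrated by Proposition \ref{conc}, and so is the average stress, since $y=g-(I-M)U$. The number of crossed points is a Poisson process run for the time $\sum_B(a^+-a^-)$. Hence $(B,\gamma)$ is thin with probability at least $1-\exp(-D^{1/5})$.

Define $\dist_A(y,y'):=\sum_{x\in A}\min(|y_x-y'_x|,1)$. If $y$ and $y'$ are the stresses of two fields in a thin envelope, then
\begin{equation}\label{thin}
\dist_B(y,y')\le D^{d-0.9\kappa},\qquad|\av_By-f_D|\le2D^{-0.9\kappa}.
\end{equation}
Tiling a cube of side $D'\in[D^2,D^4]$ with cubes of side $D$, we get from Lemma \ref{env} and \eqref{thin} that $|f_{D'}-f_D|\le CD^{-0.9\kappa}$. Therefore $f_D$ has a limit, which we denote by $f_c$, and
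\begin{equation}\label{fc}
|f_D-f_c|\le CD^{-0.9\kappa}.
\end{equation}
For fixed $D$ we have $f_D\to1$ when $\alpha\to0$. Hence $f_c\in[1/2,2]$ for small $\alpha$.

\section{Proof of Theorem \ref{main}}

\subsection{Decomposition of the proof}

The proof rests on two properties of avalanches: their conditional mean is nearly the one given by the tilt symmetry, and they are small.

\medskip

Set $N_\ell:=\ell^{\theta^2}$. An \emph{$\ell$-cell} is a cube $A$ of side $\ell^{1-\theta}$, and $\hat A$ is the set of sites within distance $\ell^{1+\theta}$ of it. A stress field $y$ is \emph{$\ell$-balanced} on $A$ if, for $\ell$-avalanches,
\begin{equation}\label{bal}
\Big|\mu_\ell\av_{x\in A}\sE_{y,x}[S;\cC\le N_\ell]-1\Big|\le\ell^{-\theta},\qquad\av_{x\in A}\sP_{y,x}(\cC>N_\ell)\le\ell^{-2\theta}.
\end{equation}
This depends only on the restriction of $y$ to $\hat A$, and it implies
\begin{equation}\label{bal2}
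\mu_\ell\av_{x\in A}\sE_{y,x}[\min(S,\ell^\theta)]\le1+2\ell^{-\theta}.
\end{equation}
For $k\in\{1,2\}$ we say that $y$ is \emph{$k$-robust} on $A$ if every $y'$ with $\dist_{\hat A}(y,y')\le k\ell^{d-\kappa/3}$ is $\ell$-balanced on $A$. Tile space with cubes $B$ of side $\sqrt\ell$, starting from a corner of $A$. The \emph{product field} $y^0$ is equal to $y_B[0]$ on each of them.

The \emph{core} of a cube $B$ of side $D$ is the set $\{d_x\ge D/4\}$. We call $(B,\gamma)$ \emph{sparse} if for each $x$ in the core, the points crossed between $a^-$ and $a^+$ within distance $D^\theta$ of $x$ have total cost at most $D^{\theta^3}$. Call a family of points $r$-connected if their sites are connected by steps of length at most $r$. For $r=D^{\theta/2}$, sparsity implies that
\begin{equation}\label{clus}
\text{an $r$-connected family of crossed points meeting the core has cost at most }r^\theta.
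\end{equation}
Indeed, otherwise a connected subfamily of at most $D^{\theta^3}+1$ points would violate the definition.

\begin{proposition}\label{key}
There exists $\ell_*$ such that if $\alpha$ is small enough, the following statements hold for all $\ell,D\ge\ell_*$.
\begin{itemize}
\item[$\mathrm B(\ell)$:] The product field is $2$-robust on a given $\ell$-cell with probability at least $1-\exp(-\ell^{1/4})$.
\item[$\mathrm S(D)$:] A pair $(B,\gamma)$ of side $D$ is sparse with probability at least $1-\exp(-D^{\theta^6})$.
\end{itemize}
\end{proposition}

The proof is given in Section \ref{secind}. The first statement passes from the product field to other systems.

\begin{lemma}\label{transfer}
Assume $\mathrm B(\ell)$, and let $A$ be an $\ell$-cell. Consider a system of range at least $\sqrt\ell$ and drives $g^-\le g^+$. Suppose that all sites within distance $2\ell^{1+\theta}$ of $A$ belong to the system and satisfy $G(g^+-g^-)\le\ell^{-\kappa}$. Then, with probability at least $1-\exp(-\ell^{1/11})$, the stress of every field between $a[g^-]$ and $a[g^+]$ is within distance $\ell^{d-\kappa/3}$ of one and the same copy of $y^0$ on $\hat A$, and is $1$-robust on $A$.
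\end{lemma}

\begin{proof}
For each tile $B$ meeting $\hat A$ take $\gamma=\gamma_B(g^-)$. By \eqref{gam} and Lemma \ref{env}, with high enough probability the envelope is thin and contains $a[g^\pm]$. By \eqref{sts} the stresses of the lower fields $a^-$ form a copy of $y^0$. Summing \eqref{thin} over the tiles bounds the distance by $C\ell^{d+d\theta-0.45\kappa}\le\ell^{d-\kappa/3}$.
\end{proof}

Call $(B,\gamma)$ \emph{good} if it is thin and sparse, and if with $r=D^{\theta/2}$ every field in its envelope has $r$-balanced stress on all $r$-cells meeting the core. By \eqref{inner} and Lemma \ref{transfer}, the statements $\mathrm S(D)$ and $\mathrm B(r)$ imply
\begin{equation}\label{good}
\PP\big((B,\gamma)\text{ is good}\big)\ge1-\exp(-D^{\theta^7}).
\end{equation}
The next lemma, proved in Section \ref{secsub}, says that avalanches are small inside good envelopes.

\begin{lemma}\label{confine}
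Let $K$ be the set of sites within distance $\ell N_\ell$ of $x_0$. Starting from an explored state, relax a finite set containing $K$ at range $\ell$. Let $\cE$ be the event that each site of $K$ is in the core of a good pair of side $\sqrt\ell$, whose envelope contains the input field from just before the relaxation until its end.
\begin{itemize}
\item[(i)] If the relaxation is started by a trigger at $x_0$, then $\PP(\cE,\ \cC>N_\ell/4)\le\exp(-\ell^{\theta^3})$.
\item[(ii)] If it is started by a trigger or by additional input outside $K$, then $\PP(\cE,\ x_0\text{ moves})\le\exp(-\ell^{\theta^3})$.
\end{itemize}
\end{lemma}

We now fix $\alpha$, and deduce the theorem from these statements.

\subsection{Regularity of the moving interface}\label{secreg}

Let $f=f_c+\delta$ with $\delta\in(0,1)$. We write
$$a(t):=u(t)+F(t),\qquad \dot u(t):=u(t+1)-u(t),\qquad y(t):=a(t)-u(t+1),$$
and $v(t):=\E\dot u_0(t)$. Then $a(t)=Ju(t)+f$, $F=y+\dot u$, $y\ge0$ and $\E F_0=f$.

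The interface might spend most of its time at heights where the environment is atypical. The following lemma excludes this. Here $[X]$ is the integer part of $X$.

\begin{lemma}\label{adapt}
Let $X$ be a bounded real field on $\Z^d$, jointly stationary with $(P_x)$, such that $\E|\nabla X|\le\Gamma$. For $n\in\Z$ let $E(0,n)$ be an event of probability at most $p$, depending on $(P_x)_{|x|\le R}$. Then, for $R,\Gamma\ge1$,
$$\PP\big(E(0,[X_0])\big)\le C(R\Gamma p)^{1/3}.$$
\end{lemma}

\begin{proof}
Let $\rho>0$ be the left-hand side, and let $E(x,n)$ be the translates of the events. Consider the sites $x_i=3Rie_1$ for $i\le T$. With probability at least $\rho/2$, at least $k=\lceil\rho T/2\rceil$ of the events $E(x_i,[X_{x_i}])$ occur. With probability at least $1-\rho/4$, the total variation of $[X_{x_i}]$ is at most $V=16TR\Gamma/\rho$.

When both hold, record $k$ of these sites together with their heights. The number of possible records is at most
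$$C_0\binom Tk2^k\binom{\lceil V\rceil+k}k\le C_0(CR\Gamma/\rho^3)^k,$$
where $C_0$ is the number of values of $[X_0]$. The events of a given record are independent. Hence $\rho/4\le C_0(CR\Gamma p/\rho^3)^k$, and we let $T\to\infty$.
\end{proof}

\begin{lemma}\label{reg}
Uniformly in $t$, $\ell$ and $x\neq x'$, we have
$$\|y_x\|_\psi\le C,\qquad\|u_x-u_{x'}\|_\psi\le C|x-x'|^\alpha,$$
$$\|\nabla J^\ell u\|_\psi\le C/\ell,\qquad\|F_x-F_{x'}\|_\psi\le C\log(2|x-x'|).$$
Moreover $u_0(t)\to\infty$ almost surely.
\end{lemma}

\begin{proof}
Iterating $u(t+1)=Ju(t)+f-y(t)$ gives
$$u(t)=tf-\sum_{k<t}J^{*k}y(t-1-k).$$
Decomposing $J^{*k}$ according to the first factor $J^R$ and using \eqref{ker}, we get for any $R$
$$\|J^{*k}-J^{*k}(\cdot+z)\|_1\le2e^{-k\mu_R}+C|z|/R .$$
For $k\ge|z|^\alpha$ take $R=|z|(k/|z|^\alpha)^2$. The sum of these norms over $k$ is then at most $C|z|^\alpha$.

As $\E y_0\le f$, we obtain $\E|\nabla u|\le C$ and $\E|\nabla a|\le C$. Apply Lemma \ref{adapt} to $X=a(t)$ and to the events $\{P_0\cap[n+1-s,n]=\emptyset\}$. This gives $\PP(y_0>s)\le Ce^{-s/3}$, and the bound on $u_x-u_{x'}$ follows. The third bound follows from it and from \eqref{ker}, since $\sum_z\nabla J^\ell(z)=0$. For the fourth one, take $R=|x-x'|$ and write
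$$F_x=f+\sum_zJ_R(z)(u_{x+z}-u_x)+(J^Ru)_x-\mu_Ru_x .$$
The sum has norm at most $C\log(2R)$. The increments of the last two terms between $x$ and $x'$ have bounded norm.

Finally let $B$ be a cube of side $D$. Since $u\ge0$ we have $u(t+1)\ge\fl{M_Bu(t)+f}$ on $B$, and thus $\lim_tu(t)\ge U_B[f]$. For $D$ large,
$$\langle(I-M_B)1,\E U_B[f]\rangle=|B|(f-f_D)\ge|B|\delta/2 .$$
The weights $(I-M_B)1$ are nonnegative and their sum is $o(|B|)$. Hence $\max_x\E U_B[f]_x\to\infty$ as $D\to\infty$. We conclude by Proposition \ref{conc} and stationarity.
\end{proof}

\subsection{Relaxing the frozen interface}

Let $\delta$ be small and $L:=\log(1/\delta)$. Set $\ell_0:=L^{\theta^{-9}}$ and $\ell_{i+1}:=\ell_i^2$, and let $m$ be the first index such that $\ell_m\ge\delta^{-20/\kappa}$. Let $\La$ be the cube of side $\delta^{-20}\ell_m^4$ centered at $0$, and $H:=|\La|$. A site of $\La$ is \emph{deep} if its distance to $\La^c$ is at least $\ell_m^2$. A quantity is \emph{negligible} if it is smaller than any fixed power of $\delta$ when $\delta$ is small. Note that $H$ is bounded by a fixed power of $1/\delta$.

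We fix $t$, large in terms of $\delta$, and drop it from the notation. Let $\cR$ be the event that $u_0\ge H^3$, and that for all $x,x'\in\La$ and $i\le m$,
$$y_x\le L^2,\qquad|F_x-F_{x'}|\le L^3,\qquad|u_x-u_0|\le H,\qquad|\nabla J^{\ell_i}u(x)|\le L^2/\ell_i .$$
By Lemma \ref{reg}, $\PP(\cR^c)$ is negligible. Set $\cS:=\cR\cap\{F_0\le2L^3\}$. Both events are determined by the explored state $a=a(t)$.

On $\cS$, let $\Delta_i\ge0$ be the least field supported in $\La$ such that
$$u+\Delta_i=\fl{a+J_{\ell_i}\Delta_i}\quad\text{on }\La .$$
It is obtained by performing the jumps $\dot u$ and relaxing $\La$ at range $\ell_i$. Its stress is $y_i=F-(I-J_{\ell_i})\Delta_i\ge0$. Therefore
\begin{equation}\label{crude}
\dot u\ind_\La\le\Delta_0\le\dots\le\Delta_m,\qquad\Delta_i\le3L^3/\mu_{\ell_i}.
\end{equation}
Because of this bound, the sites within distance $3\ell_m^2$ of $\La^c$ contribute $O(\delta^{20})$ to all the averages below. In particular
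\begin{equation}\label{cons}
\av_\La F=\av_\La y_i+\mu_{\ell_i}\av_\La\Delta_i+O(\delta^{20}).
\end{equation}

Let $\ell=\ell_i$ and $Q=J_{\ell^2}-J_\ell$. We pass from $\Delta_i$ to $\Delta_{i+1}$ as follows. Let $V$ be the current configuration, and let $\nu$, initially zero, be the part of $V-u$ whose push through $Q$ has been delivered. We raise the coordinates of $\nu$ continuously, one at a time, towards $V-u$, and we relax $\La$ at range $\ell$ after each trigger. The procedure ends with $\nu=V-u=\Delta_{i+1}$. Between avalanches,
\begin{equation}\label{stable}
V=\fl{J_\ell V+w}\qquad\text{with}\quad w=f+J^\ell u+Q\nu .
\end{equation}
On $\cS$, \eqref{ker} and \eqref{crude} give $|\nabla w|\le\ell^{-1+\theta}$ in $\La$. The drive $w$ depends on the environment, so we need an estimate which is uniform in it.

\begin{lemma}\label{unif}
There is an event $\cG$, whose complement has negligible probability, such that the following holds on $\cG\cap\cS$. Let $\ell=\ell_i$ with $i\le m$, let $x_0$ be deep, and let $K'$ be the set of sites within distance $\ell^{1+2\theta}$ of $x_0$. Consider two configurations, each equal to $u$, to $u+\Delta_i$, or to one met in the procedure above. Suppose that they satisfy \eqref{stable} on $K'$ with drives which differ by at most $\tau:=\ell^{-2\kappa}$. Then:
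\begin{itemize}
\item[(i)] for each cube $B$ of side $\sqrt\ell$ within distance $\ell^{1+\theta}$ of $x_0$, their inputs lie in the envelope of one good pair $(B,\gamma)$;
\item[(ii)] their stresses are $\ell$-balanced on every $\ell$-cell containing $x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
First fix a deterministic integer $n\ge H^3$, which stands for $[u_0]$, and consider the system $(K',\ell)$. Write $\mu=\mu_\ell$ and $\omega_x:=\sum_{x'\notin K'}J_\ell(x-x')$, so that $G(\mu+\omega)=1$.

Let $\mathcal N$ be the set of functions $w'$ on $K'$ with the following properties. They are constant on the cubes of a grid of mesh $\ell^{1-3\kappa}$, take values in $\mu n+\tau\Z$, satisfy $|w'-\mu n|\le7H$, and vary by at most $3\tau$ over distance $\sqrt\ell$. Then $|\mathcal N|\le\exp(\ell^{1/100})$. For $w'\in\mathcal N$ set
$$g^\pm:=w'\pm2\tau+(n\pm2H)\omega .$$
Within distance $4\ell^{1+\theta}$ of $x_0$, the quantity $G\omega\le(1-\mu)^{\ell^{2\theta}/2}$ is negligible. In this region $G$ agrees with $\sum_kJ_\ell^{*k}$ up to a negligible error. Hence $G(g^+-g^-)\le\ell^{-\kappa}$ there. Moreover, for each cube $B$ as in (i) there is $s\in\tau\Z$, with $|s-n|\le H^2$, such that $|Gg^\pm-s|\le\ell^{-\kappa}$ on $B$. Let $g^s$ be the drive such that $Gg^s\equiv s$.

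Let $E(0,n)$ be the event that one of the following properties fails, for some $i$, $x_0$, $w'$ and $B$.
\begin{itemize}
\item The fields $a[g^\pm]$ lie in the envelope of $(B,\gamma_B(g^s))$, for the above choice of $s$.
\item The conclusion of Lemma \ref{transfer} holds for $g^\pm$ on all cells containing $x_0$.
\item One has $U[g^+]\ge0$.
\item The pair $(B,\gamma_B(g^s))$ is good for every $s\in\tau\Z$ with $|s-n|\le H^2$.
\end{itemize}
By \eqref{gam}, Lemmas \ref{env} and \ref{transfer} and Proposition \ref{conc}, each of the first three fails with probability at most $2\exp(-\ell^{1/11})$. This allows a union bound over $\mathcal N$. The last one involves only polynomially many pairs in terms of $1/\delta$, so \eqref{good} is sufficient. Hence $\PP(E(0,n))$ is negligible. We set $E(0,n)=\emptyset$ for $n<H^3$, and $\cG:=E(0,[u_0])^c$. By Lemma \ref{adapt}, $\PP(\cG^c)$ is negligible.

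Now work on $\cG\cap\cS$ with $n=[u_0]$. The heights in $\La$ lie in $[n-2H,n+2H]$, and by \eqref{stable} we have $|w-\mu n|\le6H$. The gradient bound gives some $w'\in\mathcal N$ within $2\tau$ of both drives. So for each of the two configurations $V$, the input received from $w$ and from outside $K'$ lies between $g^-$ and $g^+$.

Thus $V$ is a supersolution for $g^-$, and $V\ge U[g^-]$. Conversely, $V$ was reached from $0\le U[g^+]$ by jumps during which this external input never exceeded $g^+$. By induction on the jumps, $V\le U[g^+]$. Hence both input fields lie between $a[g^-]$ and $a[g^+]$, and (i) and (ii) follow.
\end{proof}

\subsection{Comparison of the successive ranges}\label{secend}

The mean amount of undelivered push at range $\ell_i$ is
$$\pi_i:=\mu_{\ell_i}\E[\av_\La\Delta_i;\cS].$$

\begin{lemma}\label{tele}
For $\delta$ small and $t$ large, we have
\begin{align}
\pi_i&=\big(1+O(\ell_i^{-\theta/2})\big)\pi_{i+1}+O(\delta^{19})\quad\text{for }i<m,\label{mid}\\
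\pi_m&=\E[\av_\La F-f_c;\cS]+O(\delta^8),\label{top}\\
\mu_{\ell_0}\E[\av_\La\dot u;\cS]\le\pi_0&\le\ell_0^{2d+1}v(t-1)+O(\delta^{19}).\label{bot}
\end{align}
\end{lemma}

\begin{proof}
Let $\ell=\ell_i$ and run the procedure leading from $\Delta_i$ to $\Delta_{i+1}$. The total input delivered is at most $H^2$, and so is the expected number of triggers. By Lemma \ref{unif}(i), on $\cG\cap\cS$ the event $\cE$ of Lemma \ref{confine} holds for every avalanche and every deep $x_0$. Hence, outside an event of negligible probability, two things are true. The avalanches triggered at deep sites have cost at most $N_\ell$, and the other ones move no site at distance more than $2\ell_m^2$ from $\La^c$.

Let $T$ be the total mass of the avalanches of cost at most $N_\ell$ triggered at deep sites. We have shown that
$$\E[\av_\La(\Delta_{i+1}-\Delta_i);\cS]=\E[T;\cS]/H+O(\delta^{19}).$$
Since triggers occur at rate one per unit of input,
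$$\E[T;\cS]=\E\Big[\sum_z\int\sum_{x\text{ deep}}Q(x-z)\,\sE_{y,x}[S;\cC\le N_\ell]\,d\nu_z;\ \cS\Big],$$
where $y$ is the current stress. The inner sum is at most $N_\ell$. Suppose that $\cG$ holds and that $z$ is at distance more than $3\ell_m^2$ from $\La^c$. Split the sum into cells and use Lemma \ref{unif}(ii), \eqref{bal} and \eqref{smooth}. The inner sum is then
$$\mu_\ell^{-1}\big(\mu_\ell-\mu_{\ell^2}+O(\ell^{-\theta})\big).$$
As the final value of $\nu$ is $\Delta_{i+1}$, we obtain
$$\frac{\pi_{i+1}}{\mu_{\ell^2}}-\frac{\pi_i}{\mu_\ell}=\frac{\mu_\ell-\mu_{\ell^2}+O(\ell^{-\theta})}{\mu_\ell}\,\frac{\pi_{i+1}}{\mu_{\ell^2}}+O(\delta^{19}),$$
which is \eqref{mid}.

By Lemma \ref{unif}(i), \eqref{thin} and \eqref{fc}, on $\cG\cap\cS$ the average of $y_m$ over any deep cube of side $\sqrt{\ell_m}$ is $f_c+O(\delta^9)$. Together with \eqref{cons}, this gives \eqref{top}.

The lower bound in \eqref{bot} is contained in \eqref{crude}. For the upper bound, let $x_0$ be a deep site such that $\dot u=0$ within distance $\ell_0^2$ of it. Then both $u$ and $u+\Delta_0$ satisfy \eqref{stable} on $K'$, with $\ell=\ell_0$ and $\nu=0$. The pushes $J_{\ell_0}\dot u$ which start the relaxation vanish on $K$. By Lemmas \ref{unif}(i) and \ref{confine}(ii), we have $\Delta_0(x_0)=0$ outside an event of negligible probability. Hence
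$$\pi_0\le3L^3(3\ell_0^2)^d\,\PP(\dot u_0>0)+O(\delta^{19}).$$
Finally $\dot u_0(t)>0$ requires a point of $P_0$ in $(a_0(t-1),a_0(t)]$. This has probability at most $\E[a_0(t)-a_0(t-1)]=v(t-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\E F_0=f$, we have
$$\delta=\E[\av_\La F-f_c;\cS]+\E[\av_\La F-f_c;\cS^c].$$
On $\cR\setminus\cS$ we have $F\ge L^3$ and $y\le L^2$ throughout $\La$, so that $\dot u/2\le F-f_c\le2\dot u$. On $\cR^c$ we write $F-f_c=\dot u+(y-f_c)$, and the contribution of $y-f_c$ is negligible. Thus the second term lies between $1/2$ and $2$ times $\E[\av_\La\dot u;\cS^c]$, up to a negligible error.

By \eqref{mid} and \eqref{top}, the first term lies between $\pi_0/2$ and $2\pi_0$, up to $O(\delta^8)$. Using \eqref{bot}, we get for all large $t$
$$c\,\ell_0^{-\alpha}v(t)-\delta^2\le\delta\le2\ell_0^{2d+1}\big(v(t-1)+v(t)\big)+\delta^2 .$$
As $\ell_0$ is a power of $|\log\delta|$, averaging over $t$ proves (ii). Part (i) follows from (ii) by monotonicity in $f$.
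\end{proof}

\section{Proof of Proposition \ref{key}: induction on scales}\label{secind}

\subsection{Subcritical relaxations}\label{secsub}

If the stress is balanced at range $r$, then a relaxation at a larger range $\ell$ is a subcritical cascade of $r$-avalanches. We need a weighted version of this fact, which allows for a set $Z$ of uncontrolled sites.

Let $r<\ell$, $N:=r^\theta$ and $\eta:=\mu_\ell/8$, and assume that $\eta\ge N^{-1/10}$. With $Q=J_\ell-J_r$, set
$$q:=(1+\eta)^5\,\overline Q/\mu_r .$$
By \eqref{smooth} we have $\|q\|_1\le(1+\eta)^5(1-7\eta)\le1-\eta$. Let $\phi:\Z^d\to(0,1]$ satisfy $\phi(x')\le(1+\eta)\phi(x)$ whenever $|x-x'|\le rN$. The function $h:=\sum_{k\ge0}q^{*k}\phi$ has the same property, and
$$h=\phi+qh\le1/\eta .$$

\begin{lemma}\label{sub}
Let $Z\subset\La$ be finite sets. Starting from an explored state, add an input $g\ge0$ determined by that state, and relax $\La$ at range $\ell$. Let $\Delta_x$ and $\cC_x$ be the displacement and the cost at $x$. Let $\cE$ be the event that:
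\begin{itemize}
\item[(a)] every input field between the initial and the final one has $r$-balanced stress on all $r$-cells meeting $\La\setminus Z$;
\item[(b)] every $r$-connected family of crossed points in $\La\setminus Z$ has cost at most $N$;
\item[(c)] $\langle h,g\rangle+\langle h,\Delta\ind_Z\rangle\le w$.
\end{itemize}
Then $\PP\big(\cE,\ \sum_{x\notin Z}\phi(x)\cC_x\ge t\big)\le\exp(4w-tN^{-5/2})$.
\end{lemma}

\begin{proof}
Call \emph{rough} the input $g$ and the pushes of the jumps made in $Z$. Since $J_\ell h\le J_rh+qh\le3h$, on $\cE$ the total rough input has $h$-weight at most $3w$.

We perform the relaxation by repeating three operations. We deliver the pending rough input to $\La\setminus Z$. We deliver to $\La\setminus Z$, one source site at a time, the pushes through $Q$ of the jumps made outside $Z$. We deliver all pending input to $Z$. The first two operations are done continuously, and after each trigger $\La\setminus Z$ is relaxed at range $r$.

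Let $\nu$ be the displacement outside $Z$ whose push through $Q$ has been delivered, and $\nu'$ the remaining displacement outside $Z$. Let $n_x$ be the number of jumps at $x\notin Z$. Set
$$X:=\langle\phi,\nu\rangle+\langle h,\nu'\rangle+\tfrac\eta N\langle\phi,n\rangle,\qquad\lambda:=\eta^2/(3N).$$
An $r$-avalanche of cost at most $N$ triggered at $x$ increases $X$ by at most
$$Y:=(1+\eta)h(x)\big(\min(S,N)+\eta\big).$$
We have $\lambda Y\le\eta$, and thus $e^{\lambda Y}-1\le(1+\eta)\lambda Y$.

Suppose that the current stress is balanced as in (a), and that we deliver the push of one unit of mass located at $z$. This lowers $X$ by $(qh)(z)$. Splitting into cells and using \eqref{bal2}, the compensator of the increments $e^{\lambda Y}-1$ is at most
$$\lambda(1+\eta)^2\sum_{x\in\La\setminus Z}Q(x-z)h(x)\big(\sE_{y,x}[\min(S,N)]+\eta\big)\le\lambda(qh)(z).$$
For one unit of rough input at $x$, the compensator is at most $4\lambda Nh(x)$.

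Let $\rho$ be the rough input delivered so far, and consider $\exp(\lambda X-4\lambda N\langle h,\rho\rangle)$. We set it to zero as soon as an avalanche has cost larger than $N$ or the stress fails to be balanced. The resulting process is a supermartingale started from $1$. On $\cE$ it is never set to zero, and at the end $X\ge\frac\eta N\sum_{x\notin Z}\phi(x)\cC_x$. Markov's inequality gives the bound $\exp(12\lambda Nw-\lambda\eta t/N)$, which is smaller than the one claimed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{confine}]
Take $r=\ell^{\theta/4}$, so that $N^4=N_\ell$. Consider an $\ell$-avalanche restricted to $K$, triggered anywhere in $K$. On $\cE$, conditions (a) and (b) hold by the definition of good pairs and \eqref{clus}, and the first jump has cost at most $N$. Apply Lemma \ref{sub} with $Z=\emptyset$ and $\phi\equiv1$, where $g$ is the push of the first jump, $w=N/\eta$ and $t=N^4/8$. The probability that $\cE$ holds and that the restricted avalanche has cost larger than $N_\ell/4$ is at most $e^{-N}$.

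An avalanche of cost at most $N_\ell/4$ started at $x_0$ does not feel the restriction, which proves (i). For (ii), deliver continuously the pushes that $K$ receives from outside, and relax $K$ after each trigger. These triggers are within distance $\ell$ of $K^c$, and on $\cE$ there are at most $|K|N$ of them. None of the avalanches reaches $x_0$ unless its cost exceeds $N_\ell/4$, and a union bound concludes.
\end{proof}

\subsection{The induction step for $\mathrm S(D)$}

Set $D_0:=D^{\theta^4}$ and $r:=D_0^{\theta/2}$. We assume $\mathrm S(D_0)$ and $\mathrm B(r)$, and prove $\mathrm S(D)$.

The field $a^+$ is obtained from $a^-$ by adding the input $2b$ and relaxing $B$ at range $D$. Consider the cubes $B'$ of side $D_0$ contained in $\{d_x\ge D/16\}$, with corners on a grid of mesh $D_0/8$. Their cores cover $\{d_x\ge D/8\}$. To each of them attach the deterministic drive $\gamma'=\gamma_{B'}(\gamma-b)$, and call $B'$ bad if $(B',\gamma')$ is not sparse. We claim that the following properties hold together with probability at least $1-\exp(-D^{\theta^5/30})$.
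\begin{enumerate}
\item The pair $(B,\gamma)$ is thin, and $a^\pm$ lie in the envelope of each $(B',\gamma')$.
\item All fields between $a^-$ and $a^+$ have $r$-balanced stress on the $r$-cells meeting $\{d_x\ge D/8\}$.
\item The cost at each site of $\{d_x\ge D/16\}$ is at most $CD_0$.
\item There are at most $CD_0$ bad cubes.
\end{enumerate}
The first two follow from \eqref{inner}, \eqref{gam} and Lemmas \ref{env} and \ref{transfer}. For the third one, by Proposition \ref{conc} and \eqref{inner}, the values $a_x^\pm$ and $U_x^\pm$ lie in a deterministic interval of length $CD_0$, which contains at most $CD_0$ points. For the last one, the cubes split into a bounded number of families of disjoint cubes. By independence and $\mathrm S(D_0)$, one family contains $D_0$ bad cubes with probability at most
$$\big(D^d\exp(-D_0^{\theta^6})\big)^{D_0}\le e^{-D_0}.$$

Fix $x_0$ in the core of $B$ and take $\phi(x)=\exp(-|x-x_0|/D^\theta)$. Then $\sum_xh(x)\le D^{2d\theta}$. By \eqref{green} we also have $h(x)\le D^{-d+2d\theta}$ when $d_x<D/8$. Since $2d\theta=\kappa/50$, on a thin pair we get
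$$\langle h,2b\rangle+\sum_{d_x<D/8}h(x)\Delta_x\le1 .$$
Let $Z$ be the union of $\{d_x<D/8\}$ and of the bad cubes. Under (1)--(4), the bad cubes have total cost at most $CD_0^{d+2}$. The event $\cE$ of Lemma \ref{sub} then holds with $w=D_0^{d+3}$, condition (b) being given by \eqref{clus}.

The set $Z$ is random, but under (4) it takes at most $\exp(D_0^2)$ values. Apply Lemma \ref{sub} to each of them with $t=D^{\theta^3}/(2e)$, and note that $D_0^{d+4}\le D^{\theta^3/2}$. Outside an event of probability $\exp(-D_0)$, the total cost within distance $D^\theta$ of $x_0$ is at most
$$et+CD_0^{d+2}\le D^{\theta^3}.$$
A union bound over $x_0$ proves $\mathrm S(D)$.

\subsection{The induction step for $\mathrm B(\ell)$}

Set $D:=\sqrt\ell$, $r:=\ell^\theta$ and $N:=N_\ell=r^\theta$. We assume $\mathrm S(D)$, $\mathrm B(D^{\theta/2})$ and $\mathrm B(r)$, and prove $\mathrm B(\ell)$.

Fix an $\ell$-cell $A$. In this subsection $\sP_y$ is the law of the $\ell$-avalanche triggered at a uniform site of $A$. Let $\cZ(y)$ be the union of the $r$-cells on which $y$ is not $1$-robust. Call the avalanche \emph{tame} for $y$ if its cost is at most $N/2$ and it moves no site of $\cZ(y)$. This notion depends only on the restriction of $y$ to $\hat A$.

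\begin{lemma}\label{visit}
For every $y$ and $z$, we have $\sP_y(\text{tame},\ z\text{ moves})\le p_*:=\ell^{-d+3d\theta}$.
\end{lemma}

\begin{proof}
We build the avalanche by generations. Generation $0$ is the $r$-avalanche of the initial trigger. Generation $k+1$ consists of the $r$-avalanches triggered while the pushes of generation $k$ through $Q=J_\ell-J_r$ are delivered. We stop when the total cost exceeds $N/2$ or when a site of $\cZ(y)$ moves. Let $\nu_k$ be the displacement due to the avalanches of generation $k$ which are completed before we stop.

Until we stop, the current stress is within distance $2N$ of $y$. It is therefore $r$-balanced on every $r$-cell not contained in $\cZ(y)$. For $\varphi\ge0$ let $\varphi^+(x)$ be the maximum of $\varphi$ within distance $2rN$ of $x$. By \eqref{bal2},
$$\sE_y\langle\varphi,\nu_{k+1}\rangle\le\sE_y\langle q'\varphi^+,\nu_k\rangle,\qquad q':=(1+2r^{-\theta})\overline Q/\mu_r ,$$
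and $\|q'\|_1\le1$ by \eqref{smooth}. We also have $(q'\varphi)^+\le q'\varphi^+$ and $\sE_y\langle\varphi,\nu_0\rangle\le N\|\varphi^+\|_1/|A|$.

If a tame avalanche moves $z$, then one of its at most $N$ generations has a trigger within distance $rN$ of $z$. The expected number of such triggers in generation $k+1$ is at most $\sE_y\langle Q\varphi,\nu_k\rangle$, where $\varphi$ is the indicator of this ball. Iterating the above inequalities and summing over generations gives the bound
$$CN^2(CrN^2)^d/|A|\le r^{2d}/|A|=p_* .\qedhere$$
\end{proof}

Set $\epsilon:=\ell^{-0.14\kappa}$. We couple the avalanches for two stress fields by using the same trigger and the same processes $P'$. We say that they \emph{agree} if they cross the same points and their masses differ by at most $\epsilon$.

\begin{lemma}\label{stab}
If $\dist_{\hat A}(y,y')\le2\ell^{d-\kappa/3}$, then with probability at least $1-\epsilon$, either the avalanche is not tame for $y$ or the two avalanches agree.
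\end{lemma}

\begin{proof}
Let $e$ be the sum of $|y_z-y'_z|$ over the sites moved by the avalanche for $y$, and let $\epsilon':=\ell^{-0.15\kappa}$. By Lemma \ref{visit},
$$\sP_y(\text{tame},\ e>\epsilon')\le2p_*\ell^{d-\kappa/3}/\epsilon'\le\epsilon'.$$
Now run both avalanches by parallel rounds. As long as they have crossed the same points, their displacements differ by $y'-y$ on the moved sites. The $\ell^1$ distance between their inputs is then at most the current value of $e$. A first discrepancy requires an unrevealed point of $P'$ between the two inputs. While $e\le\epsilon'$, this has conditional probability at most $\epsilon'$ in each round. A tame avalanche has at most $N$ rounds, and $(N+1)\epsilon'\le\epsilon$.
\end{proof}

Define
$$\Phi_1(y):=\sE_y[S;\text{tame}],\qquad\Phi_2(y):=\sP_y(\text{not tame}).$$
We first show that these two functions of the product field are concentrated. Modify $y$ on one tile. An avalanche which is tame for one of the two fields, and stays at distance more than $r^2$ from the tile, is the same and is tame for the other one. By Lemma \ref{visit}, $\Phi_1$ and $\Phi_2$ change by at most $2N(3D)^dp_*$. At most $C(\ell^{1+\theta}/D)^d$ tiles matter, so the sum of the squares of these bounds is at most $\ell^{-d/2+\kappa}$. By McDiarmid's inequality,
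\begin{equation}\label{mcd}
\PP\big(|\Phi_j(y^0)-\E\Phi_j(y^0)|>\ell^{-\kappa}\big)\le\exp(-\ell^{1/3}),\qquad j=1,2.
\end{equation}

\medskip

We next identify their means by using the tilt symmetry. Consider the system of range $\ell$ on a cube of side $\ell^2$ centered at $A$, and let $y^*:=y[0]$. Fix $x\in A$, and raise the drive at $x$ continuously from $0$ to $1/\ell$. By \eqref{sts}, the stress has the law of $y^*$ throughout, and the expected total displacement is $(G1)_x/\ell$. Hence the avalanche triggered at $x$ in $y^*$, restricted to the cube, has mean mass
$$(G1)_x=\mu_\ell^{-1}+O(1/\ell).$$

By Lemma \ref{env} and \eqref{good}, the event $\cE$ of Lemma \ref{confine} holds for this whole evolution, outside an event of probability smaller than any power of $\ell$. On $\cE$ there are at most $N$ triggers. So the probability that one of the avalanches has cost larger than $N/4$ is also smaller than any power of $\ell$. The sum of $1+S$ over all the avalanches has a second moment polynomial in $\ell$. By the Cauchy--Schwarz inequality, those of cost larger than $N/4$ contribute at most $\ell^{-2}$ to its mean. Dividing by the total input $1/\ell$, we obtain
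\begin{equation}\label{ident}
\E\,\sP_{y^*}(\cC>N/4)\le1/\ell,\qquad\E\,\sE_{y^*}[S;\cC\le N/4]=\mu_\ell^{-1}+O(1/\ell).
\end{equation}

The coupling in Lemma \ref{transfer} does not use $\mathrm B(\ell)$. It provides a copy of $y^0$ such that $\dist_{\hat A}(y^*,y^0)\le\ell^{d-\kappa/3}$, outside an event of probability $\exp(-\ell^{1/11})$. The same lemma at scale $r$ shows that $\cZ(y^*)\cap\hat A=\emptyset$, outside an event of probability smaller than any power of $\ell$. Applied in each tile, it also gives
$$\E|\cZ(y^0)\cap\hat A|\le\ell^{d-1/4},$$
because only the sites within distance $r^2$ of the boundary of a tile are not covered by it.

Apply Lemma \ref{visit} to $y^*$, and Lemma \ref{stab} with $y=y^*$ and $y'=y^0$. Outside an event of total probability $C\epsilon$, the avalanche for $y^*$ has cost at most $N/4$, avoids $\cZ(y^0)$, and agrees with the avalanche for $y^0$. The latter is then tame. With \eqref{ident} this gives
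$$\E\Phi_2(y^0)\le C\epsilon,\qquad|\E\Phi_1(y^0)-\mu_\ell^{-1}|\le CN\epsilon .$$

By \eqref{mcd}, with probability at least $1-\exp(-\ell^{1/4})$, both $\Phi_2(y^0)$ and $|\Phi_1(y^0)-\mu_\ell^{-1}|$ are at most $\ell^{-\kappa/8}$. On this event let $y'$ satisfy $\dist_{\hat A}(y^0,y')\le2\ell^{d-\kappa/3}$. By Lemma \ref{stab}, both quantities in \eqref{bal} are at most $CN\ell^{-\kappa/8}\le\ell^{-2\theta}$ for $y'$. Thus $y^0$ is $2$-robust, and $\mathrm B(\ell)$ holds.

\subsection{The initial scales}

Choose $\ell_*$, depending only on $d$, so large that all the preceding estimates hold above this scale. The two induction steps reduce Proposition \ref{key} to the finitely many scales in $[\ell_*,\ell_*^{3/\theta^5}]$. At such a scale $\|J_\ell\|_1\to0$ when $\alpha\to0$. It is therefore enough to check both statements, with room to spare, in the limit of uncoupled sites.

\medskip

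For $\mathrm S(D)$ we may take $\gamma=0$ by \eqref{sts}. In the limit the crossed points at $x$ are those of $P_x\cap(-b_x,b_x]$, and the costs $\cC_x$ are independent. Near the core we have $b_x\le CD^{-\kappa}$ and $\E e^{\cC_x/2}\le1+Cb_x$. The sum of $b_x$ over a ball of radius $D^\theta$ is at most $1$. The probability of not being sparse is thus at most
$$CD^d\exp(-D^{\theta^3}/2)\le\tfrac12\exp(-D^{\theta^6}).$$

For $\mathrm B(\ell)$, we have $\mu_\ell\to1$, and $y^0$ converges almost surely to a field of independent exponential variables of mean one. Uniformly in $y'$, the two averages in \eqref{bal} converge to
$$\av_A\,y'\ind_{\{y'\le N_\ell-1\}}\qquad\text{and}\qquad\av_A\,\ind_{\{y'>N_\ell-1\}}.$$
By McDiarmid's inequality, with probability at least $1-\exp(-\sqrt\ell)$ the limiting field satisfies
$$\big|\av_A\,y^0\ind_{\{y^0\le N_\ell/2\}}-1\big|\le\ell^{-3\theta},\qquad\av_A\,\ind_{\{y^0>N_\ell/2\}}\le\ell^{-3\theta}.$$
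If moreover $\dist_{\hat A}(y^0,y')\le3\ell^{d-\kappa/3}$, which is at most $\ell^{-3\theta}|A|$, then the two limiting averages for $y'$ are within $CN_\ell\ell^{-3\theta}\le\frac12\ell^{-2\theta}$ of $1$ and $0$ respectively. Hence both statements hold at the initial scales for $\alpha$ small enough, and Proposition \ref{key} is proved. \qed

\end{document}
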